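\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Solving Laplacian-Stable Linear Systems in Nearly-Linear Time\\ through Shallow LU Factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a sparse linear system can be solved in nearly-linear time whenever it is stable in the energy norm of its own graph. Let $A$ be an invertible matrix with $m$ nonzero entries. Let $S$ be the Laplacian of the graph with edge weights $\max\{|A_{uv}|,|A_{vu}|\}$, plus a small multiple of the identity. Given a bound $\kappa\ge1$ on $\norm{S^{1/2}A^{-1}S^{1/2}}$, we solve $Ax=b$ to accuracy $\epsilon$ in time $\Ot(m\kappa\log(1/\epsilon))$. We assume no symmetry, definiteness, sign pattern or diagonal dominance, and the graph is arbitrary. The theorem also holds for block matrices and connection Laplacians. Eulerian Laplacians have $\kappa=O(1)$, so it recovers the solver of [Cohen et al.\ FOCS'18] up to logarithmic factors. To our knowledge it gives the first nearly-linear time solvers on general graphs for directed Laplacians with well-conditioned matrix weights, for stabilized saddle point systems, and for Laplacian-regularized least squares with an arbitrary sparse matrix.

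The algorithm never sparsifies the matrix. It uses a structural theorem about undirected graphs to embed the system in a larger one whose \emph{exact} LU factorization has an elimination forest of logarithmic height. What remains is one short vector of unknowns per edge. A nearly-linear number of random single-edge updates determines these, at polylogarithmic cost each.
\end{abstract}

\section{Introduction}

Every square matrix $A$ has an undirected graph, with an edge of weight $\max\{|A_{uv}|,|A_{vu}|\}$ between $u$ and $v$, and this graph has a Laplacian $S$. We call $A$ \emph{Laplacian-stable} if the solutions of $Ax=b$ satisfy
\begin{equation}\label{eq:stable}
\norm{x}_S\le\kappa\,\norm{b}_{S^{-1}}
\end{equation}
for a moderate $\kappa$. Estimates of this form are the usual way to prove that a second-order differential equation or its discretization is well posed, and in that setting $1/\kappa$ is called the inf-sup constant~\cite{Bab71}.

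Spielman and Teng~\cite{ST04} solved the case $A=S$ in nearly-linear time.\footnote{The notation $\Ot$ hides factors polylogarithmic in the dimension and in the weight ratio $\rho$ of Section~\ref{sec:results}.} A central question since then has been how far this running time extends. It is known for connection Laplacians and Hermitian block diagonally dominant matrices~\cite{KLPSS16}. Building on~\cite{CKP16,CKP17}, Cohen, Kelner, Kyng, Peebles, Peng, Rao and Sidford~\cite{CKK18} obtained it for directed Laplacians by constructing sparse approximate LU factorizations of Eulerian Laplacians. Diagonal scaling extends their result to M-matrices~\cite{AJSS19}. Later work has improved the directed solvers and the sparsifiers behind them~\cite{PS22,JSS25,Ana26,PSZZ26}, and has given a deterministic solver with almost-linear running time~\cite{KMP22}.

All of these asymmetric solvers depend on the sign pattern of a Markov chain. Squaring or elimination must produce another directed graph, so that it can be sparsified again. Some restriction is to be expected, since Kyng and Zhang~\cite{KZ17} showed that Laplacians with $2\times2$ matrix weights are already as hard as general linear systems. For general systems with $n$ unknowns and $m$ nonzeros, the known bound is about $mn$ operations, which Kelner~\cite{Kel26} recently achieved in bit complexity as well.

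The classical way to use~\eqref{eq:stable} is to precondition by $S$~\cite{CG76,Wid78,FMP90}. The resulting iteration bound is proportional to
\begin{equation}\label{eq:classical}
\norm{S^{-1/2}AS^{-1/2}}\cdot\norm{S^{1/2}A^{-1}S^{1/2}}.
\end{equation}
Stability controls only the second factor. The first is $\Theta(n)$ on a directed cycle, which is why directed Laplacians needed a theory of their own.

In this paper we remove the first factor of~\eqref{eq:classical} for every matrix. In particular, inequality~\eqref{eq:stable} is the only property of Eulerian Laplacians that a nearly-linear time solver needs.

\subsection{Our Results}\label{sec:results}

Let $G=(V,E)$ be a simple undirected graph with $n$ vertices, $m$ edges and no isolated vertex. Vectors have a block $x_u\in\C^d$ at each vertex, where $d$ is a constant. A block matrix $A$ is \emph{supported on $G$} if $A_{uv}=0$ whenever $u\ne v$ are not adjacent. Its diagonal blocks are unrestricted. For $e=\{u,v\}$ we write
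\[
\alpha_e(A)=\max\{\norm{A_{uv}},\norm{A_{vu}}\}.
\]
A \emph{connection Laplacian} of $G$ is a Hermitian matrix $S$ with quadratic form
\begin{equation}\label{eq:S}
x^*Sx=\sum_{e=\{u,v\}\in E}w_e\norm{x_u-O_ex_v}^2+s\sum_{u\in V}\norm{x_u}^2 .
\end{equation}
Here each edge has a fixed orientation, a weight $w_e>0$ and a unitary matrix $O_e$, and $s>0$. Ordinary Laplacians have $O_e=I$. The \emph{weight ratio} $\rho$ is the ratio of the largest to the smallest of the numbers $w_e$ and $s$. The shift $s$ only serves to make $S$ invertible, and a polynomially small shift costs only logarithmic factors.

\begin{theorem}[Stable Systems]\label{thm:main}
Suppose we are given an invertible matrix $A$ supported on $G$, a connection Laplacian $S$ of $G$, and a number $\kappa\ge\norm{S^{1/2}A^{-1}S^{1/2}}$. Let
\[
\tau=m+\kappa\sum_{e\in E}\frac{\alpha_e(A)}{w_e}.
\]
In $\Ot(\tau)$ time we can construct a linear operator $Z$ that can be applied in $\Ot(\tau)$ time and with high probability satisfies $\norm{I-ZA}_{S\to S}\le1/2$. Consequently, for any $b$ and $\epsilon\in(0,1/2)$, in $\Ot(\tau\log(1/\epsilon))$ time we can compute $\tilde x$ with
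\[
\norm{\tilde x-A^{-1}b}_S\le\epsilon\,\norm{A^{-1}b}_S .
\]
\end{theorem}

Taking $w_e=\alpha_e(A)$ gives the bound in the abstract. The general statement pays for the average of the ratios $\alpha_e(A)/w_e$ and not for their maximum. In a convection--diffusion problem these ratios correspond to the cell P\'eclet numbers.

The simplest way to verify stability is through the Hermitian part $U_A=(A+A^*)/2$.

\begin{corollary}[Coercive Systems]\label{cor:coercive}
If $A$ is supported on $G$ and $U_A\succeq S$, then Theorem~\ref{thm:main} applies with $\kappa=1$.
\end{corollary}

Our next corollary is a noncommutative form of the solver in~\cite{CKK18}. Give each ordered pair $(u,v)$ of adjacent vertices a positive semidefinite weight $W_{uv}\in\C^{d\times d}$, and suppose that $\sum_uW_{uv}=\sum_uW_{vu}$ for every $v$. The associated \emph{matrix-weighted Eulerian Laplacian} is $(Lx)_v=\sum_uW_{uv}(x_v-x_u)$.

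\begin{corollary}[Matrix-Weighted Eulerian Laplacians]\label{cor:euler}
Suppose that $G$ is connected and that $W_{uv}+W_{vu}$ is invertible with condition number at most $\chi$ on every edge. If $\sum_vb_v=0$, then $Lx=b$ has a solution $x^\star$, and in $\Ot(\chi m\log(1/\epsilon))$ time we can compute with high probability a vector $\tilde x$ such that $\norm{\tilde x-x^\star}_{U_L}\le\epsilon\norm{x^\star}_{U_L}$. The weight ratio here is that of the numbers $\lambda_{\min}(W_{uv}+W_{vu})$.
\end{corollary}

For $d=1$ we have $\chi=1$, and this is the guarantee of~\cite[Corollary 1.2]{CKK18} up to logarithmic factors. For $d\ge2$ the weights need not commute, so eliminating one vertex can already leave the class. Corollary~\ref{cor:coercive} also gives nearly-linear time algorithms for the following problems, where $B$ is any matrix supported on $G$ with $\alpha_e(B)=O(w_e)$:
\begin{itemize}
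\item systems in $S+B$ with $U_B\succeq0$, for example with $B$ skew-Hermitian;
\item indefinite saddle point systems in $\left(\begin{smallmatrix}S&B^*\\B&-S\end{smallmatrix}\right)$;
\item minimizing $\norm{Bx-b}_{S^{-1}}^2+\nu^2\norm{x}_S^2$ for $\nu\in(0,1]$, with an extra factor $1/\nu$ in the running time;
\item Wilson--Dirac equations with positive bare mass in an arbitrary gauge field, with polylogarithmic dependence on the mass.
\end{itemize}

Theorem~\ref{thm:main} does not make every sparse system easy. On a graph of bounded degree, the choice $w_e=s=\norm A$ allows $\kappa=O(\norm A\norm{A^{-1}})$. The theorem then matches the condition number bound for conjugate gradients on the normal equations, up to logarithms. Replacing $\kappa$ by $\kappa^{1-c}$ would therefore improve that bound for all such matrices.

As in~\cite{CKK18}, we count exact arithmetic operations. Unlike their bound, ours depends on $\log\rho$. We have not optimized the logarithmic factors, and we do not claim a speedup for scalar Eulerian Laplacians.

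\subsection{Overview of Approach}

The algorithm of~\cite{CKK18} eliminates vertices and controls the fill by sampling. For a general matrix we do not know how to sample the fill. We instead change the system so that exact elimination creates very little of it.

\paragraph{From Stability to Coercivity (Section~\ref{sec:main}).}
Whatever $A$ is, the matrix $\left(\begin{smallmatrix}S&4\kappa A^*\\-4\kappa A&S\end{smallmatrix}\right)$ has Hermitian part $S\oplus S$. Stability implies that one approximate solve with it halves the error in $Ax=b$. This is iterated Tikhonov regularization, and it plays the role that partial symmetrization plays in~\cite{KMP22}. It leaves us with a matrix $M$ whose Hermitian part dominates a connection Laplacian.

\paragraph{Anchors and Exact Elimination (Section~\ref{sec:elim}).}
We give every edge its own copy of the values at its two endpoints. We then add a penalty on the difference between the copy and the true values. The penalty is asymmetric, and it is chosen to cancel the entries of $M$ that join the two endpoints. Each copy is written as an \emph{offset} from an \emph{anchor} variable, which many edges share. The anchors form a shallow forest above the vertices. When the offsets are fixed, the equations for the vertices and anchors couple only ancestors with descendants. We solve them exactly, and update the solution along a few root paths when an offset changes. Duplicated interface variables and exact coarse solves are familiar from domain decomposition~\cite{TW05}.

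\paragraph{Random Updates of the Offsets (Section~\ref{sec:step}).}
After this elimination, the residual of an offset is controlled by the penalty on its own edge. So the squared size of the residual is at most a constant times its inner product with the error, however asymmetric $M$ is. This property is called cocoercivity, and random coordinate updates are known to converge under it~\cite{CP15}. The resulting loop resembles the solver of Kelner, Orecchia, Sidford and Zhu~\cite{KOSZ13} and its dual~\cite{HJPW23}, which sample local corrections with nonuniform probabilities. Those methods minimize an energy and apply to symmetric systems.

\paragraph{Choosing the Anchors (Section~\ref{sec:anchor}).}
An offset needs many updates if a low-energy vector can make it large. On an expander one anchor keeps the offsets small on average. On a path we use a binary hierarchy, in which $n/2^j$ edges need about $2^j$ updates each. Our structural theorem says that a nearly-linear total is possible on every weighted graph. We compute expander decompositions at a sequence of scales, with capacities proportional to the \emph{square roots} of the matrix entries.

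This construction draws on several earlier ideas. Trees built from graph decompositions were used as symmetric preconditioners in~\cite{MMPRW05,KM08}. Decomposing repeatedly with respect to the previously cut edges is the expander hierarchy of~\cite{PT07}, and we handle non-nested partitions by common refinement as in~\cite{LRW25}. Admitting lighter edges scale by scale goes back to~\cite{AKPW95}. For nontrivial connections our anchors represent low eigenvectors of the clusters, as in spectral multigrid and inexact deflation~\cite{CFH03,Lus07}.

\subsection{Paper Outline}

Section~\ref{sec:main} presents the algorithm and derives our results from three statements. Section~\ref{sec:elim} proves the first, on exact elimination. Section~\ref{sec:step} proves the second, on convergence. Section~\ref{sec:anchor} proves the third, which constructs the anchors. Appendix~\ref{sec:basis} computes the local bases that are needed when some $O_e\ne I$.

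\subsection{Preliminaries}

\paragraph{Norms:} We write $\norm\cdot$ for the Euclidean norm and its operator norm. For positive semidefinite $H$ let $\norm x_H=(x^*Hx)^{1/2}$. For positive definite $H$ let $\norm X_{H\to H}=\max_{x\neq0}\norm{Xx}_H/\norm x_H$. For an edge $e=\{u,v\}$ we write $x_e=(x_u,x_v)\in\C^{2d}$.

\paragraph{Probability:} ``With high probability'' means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance.

\paragraph{Expander Decomposition:} We use the following form of the decomposition of Saranurak and Wang~\cite{SW19}, whose running time was made independent of $\phi$ in~\cite{LNPS23}. See~\cite[Theorem 3.2]{ADK25} for general vertex measures and~\cite[Section 3]{PY25} for measures together with capacities.

\begin{theorem}[Expander Decomposition]\label{thm:expander}
There is $\gamma=\log^{O(1)}n$, with $\gamma\ge1$, for which the following holds. Suppose we are given integer edge capacities $\hat c\ge0$ and an integer vertex measure $\pi\ge1$ on $G$, both bounded by $n^{O(1)}$, and $\phi\in[n^{-O(1)},1)$. In $\Ot(m)$ time we can compute with high probability a partition of $V$ such that:
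\begin{enumerate}
\item the edges between different parts have total capacity at most $\gamma\phi\,\pi(V)$;
\item for each part $C$ and each $X\subseteq C$, the edges between $X$ and $C\setminus X$ have total capacity at least $\phi\min\{\pi(X),\pi(C\setminus X)\}$.
\end{enumerate}
\end{theorem}

\paragraph{Connection Laplacians:} The next result is used only in Appendix~\ref{sec:basis}. When every $O_e$ is the identity, Theorem~\ref{thm:expander} is the only external algorithm we need.

\begin{theorem}[{\cite[Theorem 1.2]{KLPSS16}}]\label{thm:bdd}
There is a randomized algorithm that, given a connection Laplacian $S'$ with $m'$ nonzero blocks, a vector $f$ and $\xi\in(0,1/2)$, computes $y$ with $\norm{y-S'^{-1}f}_{S'}\le\xi\norm{S'^{-1}f}_{S'}$ in $\Ot(m'\log(1/\xi))$ time.
\end{theorem}

\section{Main Algorithm}\label{sec:main}

The core of the algorithm solves a system $Mx=b$, where $M$ is supported on $G$ and
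\begin{equation}\label{eq:coercive}
U_M\succeq S .
\end{equation}
Such a matrix is invertible, and we write $x^\star=M^{-1}b$. We fix numbers $p_e\ge\max\{w_e,\alpha_e(M)\}$ and put
\[
\sigma=\sum_{e\in E}p_e/w_e\ \ge\ m .
\]
We assume that $\sigma\le n^{O(1)}$. Our goal is running time $\Ot(\sigma)$.

\paragraph{Anchorings.} The following object depends only on $S$ and the numbers $p_e$.

\begin{definition}[Anchoring]\label{def:anchor}
An \emph{anchoring} of height $h$ consists of:
\begin{enumerate}
\item a rooted forest with leaf set $V$ and at most $h$ nodes on each path from a leaf to its root, whose other nodes $g$ are called \emph{anchors} and have dimensions $k_g\le12d$;
\item for each edge $e=\{u,v\}$, an anchor $g(e)$ that is a common ancestor of $u$ and $v$, a matrix $Q_e\in\C^{2d\times k_{g(e)}}$, and a \emph{mass} $\mu_e\in(0,p_e]$.
\end{enumerate}
We require that every $x$ satisfy
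\begin{equation}\label{eq:anchor}
\min_{a}\ \sum_{e\in E}\mu_e\norm{x_e-Q_ea_{g(e)}}^2\le\norm x_S^2,
\end{equation}
where $a$ assigns a vector $a_g\in\C^{k_g}$ to each anchor. The \emph{cost} of the anchoring is $R=\sum_ep_e/\mu_e$.
\end{definition}

\begin{theorem}[Cheap Anchorings]\label{thm:anchor}
In $\Ot(m)$ time we can compute with high probability an anchoring of height $O(\log(n\rho))$ and cost $\Ot(\sigma)$.
\end{theorem}

For each anchor $g$, stack the matrices $Q_e$ with $g(e)=g$ and keep a maximal independent set of columns, which may be empty. This takes linear time and does not change the left side of~\eqref{eq:anchor}. We assume from now on that it has been done.

\paragraph{The Anchored System.} Let $t=(x,a)$ be a vector with one block for each node of the forest. For $e=\{u,v\}$ define
\[
D_et=x_e-Q_ea_{g(e)},\qquad
H_e=\begin{pmatrix}2p_eI&-M_{uv}\\-M_{vu}&2p_eI\end{pmatrix}.
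\]
The off-diagonal part of $H_e$ has norm at most $p_e$. Hence every $\delta\in\C^{2d}$ satisfies
\begin{equation}\label{eq:H}
\re\delta^*H_e\delta\ge p_e\norm\delta^2
\qquad\text{and}\qquad
\norm{H_e\delta}\le3p_e\norm\delta .
\end{equation}
The state of the algorithm is a list $z$ of \emph{offsets} $z_e\in\C^{2d}$. The offsets determine $t=t(z)$ and the \emph{mismatches} $\delta_e=\delta_e(z)$ through the equations
\begin{equation}\label{eq:system}
\begin{pmatrix}Mx-b\\0\end{pmatrix}+\sum_eD_e^*H_e\delta_e=0,
\qquad \delta_e=D_et-z_e .
\end{equation}
One can think of $Q_ea_{g(e)}+z_e$ as the copy of $x_e$ held by the edge. If all mismatches vanish, then $Mx=b$.

\begin{lemma}[Exact Elimination]\label{lem:elim}
System~\eqref{eq:system} has a unique solution, which is linear in $(b,z)$. After $O(mh^3)$ preprocessing time, we can change one offset or compute one mismatch in $O(h^2)$ time, and we can output $x(z)$ in $O(mh^2)$ time.
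\end{lemma}

\paragraph{The Algorithm.} We repeatedly choose an edge and adjust its offset according to its mismatch.

\begin{algorithm}[H]
\caption{$\textsc{AnchoredSolve}(M,b,T)$, for a fixed anchoring}\label{alg:main}
\DontPrintSemicolon
$z\gets0$; initialize the data structure of Lemma~\ref{lem:elim}\;
\For{$i=1,\dots,T$}{
Sample an edge $e$ with probability $p_e/(\mu_eR)$\;
$z_e\gets z_e+\frac1{9p_e}H_e\,\delta_e(z)$\;
}
\Return $x(z)$\;
\end{algorithm}

\begin{lemma}[Convergence]\label{lem:conv}
The output $x$ of Algorithm~\ref{alg:main} satisfies
\[
\E\norm{x-x^\star}_S^2\le9R\exp\Big(-\frac T{18R}\Big)\norm{x^\star}_S^2 .
\]
\end{lemma}

We prove Lemma~\ref{lem:elim}, Lemma~\ref{lem:conv} and Theorem~\ref{thm:anchor} in the next three sections. The rest of this section derives our results from them.

\begin{lemma}\label{lem:operator}
In $\Ot(\sigma)$ time we can construct a linear operator $Z_M$ that can be applied in $\Ot(\sigma)$ time and with high probability satisfies $\norm{I-Z_MM}_{S\to S}\le1/5$.
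\end{lemma}

\begin{proof}
Compute an anchoring by Theorem~\ref{thm:anchor} and sample the $T$ edges in advance. For a fixed sequence of edges, Algorithm~\ref{alg:main} is a linear map $b\mapsto Z_Mb$. Apply Lemma~\ref{lem:conv} with $x^\star$ ranging over an $S$-orthonormal basis and add the results. The operator norm is at most the Frobenius norm, so
\[
\E\norm{I-Z_MM}_{S\to S}^2\le9dnR\exp\big(-T/(18R)\big).
\]
By Markov's inequality, $T=O(R\log(nR))$ suffices. The time bounds follow from Lemma~\ref{lem:elim} and $R=\Ot(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\tau>n^3$, use Gaussian elimination. Otherwise let
\[
\mathbf S=\begin{pmatrix}S&0\\0&S\end{pmatrix},\qquad
N=4\kappa\begin{pmatrix}0&A^*\\-A&0\end{pmatrix},\qquad M=\mathbf S+N,
\]
and group the two copies of each vertex into one block of size $2d$. Then $\mathbf S$ is a connection Laplacian of $G$ with weights $w_e$ and unitaries $O_e\oplus O_e$. The matrix $M$ is supported on $G$, and $U_M=\mathbf S$. We may take $p_e=w_e+4\kappa\alpha_e(A)$, which gives $\sigma\le4\tau$. Let $Z_M$ be the operator of Lemma~\ref{lem:operator}, and define $Zr$ to be the first half of $Z_M(0,-4\kappa r)$.

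Fix a vector $y$ and let $\mathbf y=(y,0)$, so that $(0,-4\kappa Ay)=N\mathbf y$. The exact solution for this right-hand side is
\[
\mathbf q=M^{-1}N\mathbf y=\mathbf y-M^{-1}\mathbf S\mathbf y .
\]
The matrix $\widehat N=\mathbf S^{-1/2}N\mathbf S^{-1/2}$ is skew-Hermitian. Its singular values are those of $4\kappa S^{-1/2}AS^{-1/2}$, so they are at least $4$. Therefore
\[
\norm{M^{-1}\mathbf S}_{\mathbf S\to\mathbf S}=\norm{(I+\widehat N)^{-1}}\le\tfrac14 .
\]
It follows that $\norm{\mathbf q-\mathbf y}_{\mathbf S}\le\frac14\norm y_S$ and $\norm{\mathbf q}_{\mathbf S}\le\frac54\norm y_S$. Since $ZAy$ is the first half of $Z_MM\mathbf q$,
\[
\norm{ZAy-y}_S\le\norm{Z_MM\mathbf q-\mathbf q}_{\mathbf S}+\norm{\mathbf q-\mathbf y}_{\mathbf S}
\le\Big(\frac15\cdot\frac54+\frac14\Big)\norm y_S=\frac12\norm y_S .
\]
To solve $Ax=b$, start from $x=0$ and repeat $x\gets x+Z(b-Ax)$. Each repetition multiplies the error by $I-ZA$, so $\lceil\log_2(1/\epsilon)\rceil$ repetitions suffice.
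\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coercive}]
Let $\widehat A=S^{-1/2}AS^{-1/2}$. For every $y$ we have $\norm y\norm{\widehat Ay}\ge\re y^*\widehat Ay\ge\norm y^2$. So $\widehat A$ is invertible and $\norm{\widehat A^{-1}}\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:euler}]
We may assume $\chi\le n^3$, since otherwise Gaussian elimination is fast enough. For Hermitian $W$,
\[
2\re x_v^*W(x_v-x_u)=(x_v-x_u)^*W(x_v-x_u)+x_v^*Wx_v-x_u^*Wx_u .
\]
Sum this over all ordered pairs with $W=W_{uv}$. The last two terms cancel by the Eulerian condition, and we obtain
\[
x^*U_Lx=\sum_{\{u,v\}\in E}(x_u-x_v)^*\,\frac{W_{uv}+W_{vu}}2\,(x_u-x_v).
\]
Let $\omega_e=\frac12\lambda_{\min}(W_{uv}+W_{vu})$ and $\omega=\min_e\omega_e$. Let $L_0$ have quadratic form $\sum_e\omega_e\norm{x_u-x_v}^2$. Then $L_0\preceq U_L\preceq\chi L_0$.

Fix a vertex $r$, and obtain $A$ by adding $\omega I$ to the block $L_{rr}$. Cauchy--Schwarz along a path from $r$ to $v$ gives $\omega\norm{x_v}^2\le n\,x^*U_Ax$. Thus $U_A\succeq(\omega/n^2)I$, and so
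\[
U_A\succeq S:=\tfrac12\big(L_0+(\omega/n^2)I\big).
\]
Since $\alpha_e(A)\le2\chi\omega_e$, Corollary~\ref{cor:coercive} applies with $\tau=O(\chi m)$.

Let $x^\star=A^{-1}b$. The Eulerian condition gives $\sum_v(Lx)_v=0$ for every $x$. Summing the equations $Ax^\star=b$ over all vertices therefore shows that $x^\star_r=0$. Hence $Lx^\star=b$ and $\norm{x^\star}_S\le\norm{x^\star}_{U_A}=\norm{x^\star}_{U_L}$. Finally $U_L\preceq2\chi S$, so it suffices to solve to accuracy $\epsilon/\sqrt{2\chi}$.
\end{proof}

The four problems listed in Section~\ref{sec:results} follow from Corollary~\ref{cor:coercive} in the same way. The first is immediate. For the second, negate the second block row, which makes the Hermitian part $S\oplus S$. The minimizer in the third is the first half of the solution of
\[
\begin{pmatrix}S&B^*/\nu\\-B/\nu&S\end{pmatrix}\begin{pmatrix}x\\y\end{pmatrix}=\begin{pmatrix}0\\-b/\nu\end{pmatrix},
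\]
and we obtain it to within $\epsilon\norm b_{S^{-1}}/\nu$ in the $S$-norm. For the fourth, the standard Wilson--Dirac operator has off-diagonal blocks of norm $1$. Its Hermitian part is~\eqref{eq:S} with $w_e=1/2$, with $O_e$ given by the gauge field, and with $s$ equal to the bare mass.

\section{Exact Elimination on the Anchor Forest}\label{sec:elim}

In this section we show that the anchored system has a sparse exact LU factorization, and that single entries of its solution are cheap to maintain. We count a node as one of its own ancestors. Two nodes are \emph{comparable} if one is an ancestor of the other.

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
System~\eqref{eq:system} is $Kt=f$, where
\[
K=\begin{pmatrix}M&0\\0&0\end{pmatrix}+\sum_eD_e^*H_eD_e,
\qquad
f=\begin{pmatrix}b\\0\end{pmatrix}+\sum_eD_e^*H_ez_e .
\]
By~\eqref{eq:coercive} and~\eqref{eq:H},
\[
\re t^*Kt\ge\norm x_S^2+\sum_ep_e\norm{D_et}^2 .
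\]
If the right side is zero, then $x=0$ and $Q_ea_{g(e)}=0$ for all $e$. This forces $a=0$, because we removed dependent columns. So $U_K$ is positive definite, and every principal submatrix of $K$ is invertible. In particular the solution is unique and linear in $(b,z)$, and block elimination succeeds in any order.

Next we determine the nonzero blocks of $K$. The term $D_e^*H_eD_e$ involves only the nodes $u$, $v$ and $g(e)$. Its $(u,v)$ block is $-M_{uv}$ and its $(v,u)$ block is $-M_{vu}$, so these cancel the corresponding blocks of $M$. Every remaining nonzero block of $K$ joins two comparable nodes.

Eliminate the nodes so that children precede their parents. When a node is eliminated, its remaining neighbors are among its ancestors. There are at most $h$ of these and they are pairwise comparable. So the step takes $O(h^2)$ time, and it creates fill only between comparable nodes. The forest has at most $nh\le2mh$ nodes. In $O(mh^3)$ time we thus obtain block triangular factors
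\[
K=\mathfrak L\,\mathfrak U,
\]
where $\mathfrak L_{ij}$ and $\mathfrak U_{ji}$ vanish unless $i$ is an ancestor of $j$.

The data structure stores $z$ and $y=\mathfrak L^{-1}f$. Let $P$ be the set of ancestors of some node $j$. The columns of $\mathfrak L$ indexed by $P$ are supported on $P$. Hence, if $f$ changes only at $j$, then $y$ changes only on $P$, and one forward substitution with $\mathfrak L_{PP}$ finds the change. Likewise the rows of $\mathfrak U$ indexed by $P$ are supported on $P$. Hence $\mathfrak U_{PP}t_P=y_P$, and one back substitution finds $t_j$. Both operations take $O(h^2)$ time.

Changing $z_e$ changes $f$ only at $u$, $v$ and $g(e)$. Computing $\delta_e$ requires $t$ only at the same three nodes. A full back substitution gives $x(z)$ in $O(mh^2)$ time.
\end{proof}

\section{Single Step Analysis}\label{sec:step}

In this section we prove Lemma~\ref{lem:conv}. For any anchor values $a^\circ$, the offsets $z_e=D_e(x^\star,a^\circ)$ make $t=(x^\star,a^\circ)$ the solution of~\eqref{eq:system}. Our potential $\Psi$ is the squared distance to this family of correct offsets, weighted by the masses. We compare it with an error energy $\Phi$:
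\[
\Psi(z)=\min_{a^\circ}\sum_e\mu_e\norm{z_e-D_e(x^\star,a^\circ)}^2,
\qquad
\Phi(z)=\norm{x(z)-x^\star}_S^2+\sum_ep_e\norm{\delta_e(z)}^2 .
\]
Fix $z$ and write $t=(x,a)=t(z)$. Let $a^\circ$ attain the minimum in $\Psi(z)$, and set
\[
t^\circ=(x^\star,a^\circ),\qquad \zeta_e=z_e-D_et^\circ .
\]
Then $\Psi(z)=\sum_e\mu_e\norm{\zeta_e}^2$. We first show that the updates point toward the correct offsets on average.

\begin{lemma}\label{lem:identity}
$\Phi(z)\le-\re\sum_e\zeta_e^*H_e\delta_e$.
\end{lemma}

\begin{proof}
Multiply the first equation of~\eqref{eq:system} on the left by $(t-t^\circ)^*$. Since $Mx-b=M(x-x^\star)$ and $D_e(t-t^\circ)=\delta_e+\zeta_e$, we get
\[
(x-x^\star)^*M(x-x^\star)+\sum_e\delta_e^*H_e\delta_e=-\sum_e\zeta_e^*H_e\delta_e .
\]
Take real parts and apply~\eqref{eq:coercive} and~\eqref{eq:H}.
\end{proof}

\begin{lemma}\label{lem:compare}
For all $z$ we have $\frac12\Psi(z)\le\Phi(z)\le9R\,\Psi(z)$. Moreover $\Psi(0)\le\norm{x^\star}_S^2$.
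\end{lemma}

\begin{proof}
For any anchor values $a'$,
\[
z_e-D_e(x^\star,a-a')=D_e(x-x^\star,a')-\delta_e .
\]
Choose $a'$ to attain the minimum in~\eqref{eq:anchor} for the vector $x-x^\star$. Using $\mu_e\le p_e$,
\[
\Psi(z)\le2\norm{x-x^\star}_S^2+2\sum_e\mu_e\norm{\delta_e}^2\le2\Phi(z).
\]
For the other direction, Lemma~\ref{lem:identity}, inequality~\eqref{eq:H} and Cauchy--Schwarz give
\[
\Phi(z)\le3\sum_ep_e\norm{\zeta_e}\norm{\delta_e}\le3\Big(\sum_ep_e\norm{\zeta_e}^2\Big)^{1/2}\Phi(z)^{1/2}.
\]
Since $p_e\le R\mu_e$, this yields $\Phi(z)\le9R\,\Psi(z)$. The bound on $\Psi(0)$ is~\eqref{eq:anchor} applied to $x^\star$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
Let $z'$ be the result of one step from $z$. We bound $\Psi(z')$ from above by keeping the same $a^\circ$. If edge $e$ is sampled, then $\zeta_e$ becomes $\zeta_e+H_e\delta_e/(9p_e)$, and the other vectors $\zeta_{e'}$ do not change. Therefore
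\begin{align*}
\E\Psi(z')-\Psi(z)
&\le\sum_e\frac{p_e}{\mu_eR}\cdot\mu_e\left(\frac{2\re\zeta_e^*H_e\delta_e}{9p_e}+\frac{\norm{H_e\delta_e}^2}{81p_e^2}\right)\\
&\le\frac1{9R}\left(2\re\sum_e\zeta_e^*H_e\delta_e+\sum_ep_e\norm{\delta_e}^2\right)
\le-\frac{\Phi(z)}{9R}\le-\frac{\Psi(z)}{18R}.
\end{align*}
The last three inequalities use~\eqref{eq:H}, Lemma~\ref{lem:identity} and Lemma~\ref{lem:compare}, in that order. After $T$ steps we thus have $\E\Psi\le\exp(-T/(18R))\norm{x^\star}_S^2$. The lemma follows from $\norm{x-x^\star}_S^2\le\Phi\le9R\,\Psi$.
\end{proof}

\section{Constructing Cheap Anchorings}\label{sec:anchor}

In this section we prove Theorem~\ref{thm:anchor}. We first compute one partition for each scale. We then show that low-energy vectors are close to a fixed low-dimensional subspace on each part. Finally we assemble the parts into a forest.

\subsection{A Sequence of Partitions}

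Let $\ell_e=p_e/w_e\ge1$, so that $\sum_e\ell_e=\sigma$. For $i\ge0$ define
\[
\lambda_i=4^{-i}\max_ep_e,\qquad c^{(i)}_e=\sqrt{p_e/\lambda_i}.
\]
Then $c_e^{(0)}\le1$ and $c_e^{(i+1)}=2c_e^{(i)}$. Put $F_{-1}=E$ and $\phi=1/(12\gamma)$. For $i=0,1,\dots$ we apply Theorem~\ref{thm:expander} to the whole graph $G$, with capacities and measure
\begin{equation}\label{eq:measure}
\hat c^{(i)}_e=\min\big\{\lfloor c_e^{(i)}\rfloor,\ \lceil\sigma\rceil+1\big\},
\qquad
\pi_i(v)=\Big\lceil\ \sum_{e\ni v}\ell_e+\sum_{e\ni v,\ e\in F_{i-1}}c_e^{(i)}\Big\rceil .
\end{equation}
Let $\mathcal P_i$ be the resulting partition. Let $F_i$ be the set of all edges of $G$ that join different parts, including those of capacity zero. We stop at the first index $J$ with $F_J=\emptyset$. The partitions need not be nested. We condition on the success of all calls to Theorem~\ref{thm:expander}.

\begin{lemma}\label{lem:cuts}
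For $0\le i\le J$ we have $\sum_{e\in F_{i-1}}c_e^{(i)}\le4\sigma$ and $\pi_i(V)\le12\sigma$. Moreover $J=O(\log(n\rho))$.
\end{lemma}

\begin{proof}
The first bound holds for $i=0$ because $m\le\sigma$. Suppose that it holds for $i$. Then $\pi_i(V)\le2\sigma+8\sigma+n\le12\sigma$. In particular the inputs to Theorem~\ref{thm:expander} are polynomially bounded, and
\[
\sum_{e\in F_i}\hat c_e^{(i)}\le12\gamma\phi\sigma=\sigma .
\]
So no edge of $F_i$ has the truncated capacity $\lceil\sigma\rceil+1$, and $c_e^{(i)}\le\hat c_e^{(i)}+1$ on $F_i$. This gives
\[
\sum_{e\in F_i}c_e^{(i)}\le\sigma+m\le2\sigma .
\]
Doubling proves the first bound for $i+1$.

The last display also shows that $F_i$ is empty once every $c_e^{(i)}$ exceeds $2\sigma$. Since $w_e\le p_e\le\sigma w_e$, we have $c_e^{(i)}\ge2^i/\sqrt{\sigma\rho}$. Hence $J=O(\log(\sigma\rho))=O(\log(n\rho))$.
\end{proof}

\subsection{Low-Energy Vectors on a Single Part}

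Fix $i$ and a part $C\in\mathcal P_i$, and drop the index $i$ from the notation. Let $\Pi$ be the diagonal matrix with entries $\lambda\pi(u)$ for $u\in C$, acting on scalar or block vectors as appropriate. Let $L_C$ be the scalar Laplacian of $G[C]$ with weights $w_e$. Let $S_C$ be given by~\eqref{eq:S} with both sums restricted to $G[C]$.

The capacities were chosen so that Cheeger's argument gives the following inequality.

\begin{lemma}\label{lem:cheeger}
Every $f\in\mathbb R^C$ satisfies $\min_{a\in\mathbb R}\norm{f-a\mathbf 1}_\Pi^2\le(2/\phi^2)\,f^\top L_Cf$.
\end{lemma}

\begin{proof}
Subtract a $\pi$-median from $f$, and let $y$ be the positive or the negative part of the result. The support of $y$ has measure at most $\pi(C)/2$. Apply the expansion guarantee to the sets $\{u:y_u^2>r\}$ and integrate over $r>0$. Since $\hat c_e\le c_e=\sqrt{w_e/\lambda}\cdot\sqrt{\ell_e}$, we obtain
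\begin{align*}
\phi\sum_{u\in C}\pi(u)y_u^2
&\le\sum_{e=\{u,v\}\subseteq C}c_e\,|y_u-y_v|\,(y_u+y_v)\\
&\le\Big(\frac{y^\top L_Cy}\lambda\Big)^{1/2}\Big(\sum_{e=\{u,v\}\subseteq C}\ell_e(y_u+y_v)^2\Big)^{1/2}
\le\Big(\frac{y^\top L_Cy}\lambda\Big)^{1/2}\Big(2\sum_{u\in C}\pi(u)y_u^2\Big)^{1/2}.
\end{align*}
The last step uses $\pi(u)\ge\sum_{e\ni u}\ell_e$. Rearranging gives $\norm y_\Pi^2\le(2/\phi^2)\,y^\top L_Cy$. Now add the inequalities for the positive and negative parts. Their energies sum to at most $f^\top L_Cf$.
\end{proof}

Let $\theta=2\phi^{-2}\ln n$. Then $1\le\theta\le\log^{O(1)}n$.

\begin{lemma}[Local Basis]\label{lem:basis}
In $\Ot(|C|+|E(G[C])|)$ time we can compute a dimension $k\le12d$ and matrices $Q^C_u\in\C^{d\times k}$ for $u\in C$ such that, with high probability, every $x\in(\C^d)^C$ satisfies
\[
\min_{a\in\C^k}\ \lambda\sum_{u\in C}\pi(u)\norm{x_u-Q_u^Ca}^2\le4\theta\,\norm x_{S_C}^2 .
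\]
\end{lemma}

If every $O_e$ is the identity, take $Q_u^C=I$ and apply Lemma~\ref{lem:cheeger} to the real and imaginary parts of each coordinate. The general case is proved in Appendix~\ref{sec:basis}.

\subsection{Assembling the Forest}

\begin{proof}[Proof of Theorem~\ref{thm:anchor}]
For $0\le j\le J$, let $\mathcal R_j$ be the common refinement of $\mathcal P_j,\mathcal P_{j+1},\dots,\mathcal P_J$. Each $\mathcal R_j$ refines $\mathcal R_{j+1}$. The anchors are the pairs $(j,X)$ with $X\in\mathcal R_j$. The parent of a vertex $u$ is the anchor $(0,X)$ with $u\in X$. For $j<J$, the parent of $(j,X)$ is the anchor $(j+1,X')$ with $X\subseteq X'$. This forest has height $J+2$.

The \emph{level} of an edge $e=\{u,v\}$ is the least $j\ge0$ such that $e$ lies in none of $F_j,\dots,F_J$. An edge of level $j$ belongs to $F_{j-1}$, and its endpoints lie in a common part $X\in\mathcal R_j$. Let $C$ be the part of $\mathcal P_j$ that contains $X$. With $\Gamma=4\theta(J+1)$, set
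\[
g(e)=(j,X),\qquad
Q_e=\begin{pmatrix}Q^C_u\\Q^C_v\end{pmatrix},\qquad
\mu_e=\frac1\Gamma\min\big\{p_e,\ \lambda_jc_e^{(j)}\big\}.
\]
Clearly $0<\mu_e\le p_e$.

We first bound the cost. Since $p_e=\lambda_j(c_e^{(j)})^2$, an edge of level $j$ has $p_e/\mu_e=\Gamma\max\{1,c_e^{(j)}\}$. These edges lie in $F_{j-1}$, so Lemma~\ref{lem:cuts} gives
\[
R\le\Gamma\big(m+4\sigma(J+1)\big)=\Ot(\sigma).
\]

Next we verify~\eqref{eq:anchor}. Fix $x$. For each $j$ and each $C\in\mathcal P_j$, let $a_{j,C}$ be the minimizer in Lemma~\ref{lem:basis} for the restriction $x_C$. Give this value to every anchor $(j,X)$ with $X\subseteq C$. By~\eqref{eq:measure}, the edges of level $j$ at a vertex $u$ have total mass at most $\lambda_j\pi_j(u)/\Gamma$. Therefore
\begin{align*}
\sum_{e\text{ of level }j}\mu_e\norm{x_e-Q_ea_{g(e)}}^2
&\le\frac1\Gamma\sum_{C\in\mathcal P_j}\lambda_j\sum_{u\in C}\pi_j(u)\norm{x_u-Q_u^Ca_{j,C}}^2\\
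&\le\frac{4\theta}\Gamma\sum_{C\in\mathcal P_j}\norm{x_C}_{S_C}^2\le\frac{\norm x_S^2}{J+1}.
\end{align*}
Summing over the $J+1$ levels proves~\eqref{eq:anchor}.

Each level requires one expander decomposition, one application of Lemma~\ref{lem:basis} to each of its disjoint parts, and one sort to compute $\mathcal R_j$ from $\mathcal R_{j+1}$. So the total time is $\Ot(m)$. A union bound over these calls gives the success probability.
\end{proof}

\appendix

\section{Finding a Local Basis}\label{sec:basis}

Here we prove Lemma~\ref{lem:basis} for general unitaries $O_e$. We keep the notation of that lemma and let
\[
\mathcal N=\Pi^{-1/2}S_C\Pi^{-1/2},\qquad \mathcal G=\mathcal N^{-1}.
\]
We first show that $\mathcal G$ has few large eigenvalues. The trace comparison in the proof is the discrete form of Kato's diamagnetic inequality.

\begin{lemma}\label{lem:count}
Fewer than $6d$ eigenvalues of $\mathcal G$ exceed $\theta$.
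\end{lemma}

\begin{proof}
Let $\mathcal N_0=\Pi^{-1/2}L_C\Pi^{-1/2}$. By Lemma~\ref{lem:cheeger}, all but one of its eigenvalues are at least $\phi^2/2$. Hence
\[
\tr\exp(-\theta\mathcal N_0)\le1+n\exp(-\theta\phi^2/2)=2 .
\]
Let $\mathcal N'\preceq\mathcal N$ be defined like $\mathcal N$ but with $s=0$. Choose $\beta$ so large that $\beta I-\mathcal N_0$ is entrywise nonnegative. Each block of $\beta I-\mathcal N'$ is the corresponding entry of $\beta I-\mathcal N_0$ times a unitary matrix. Expanding a power as a sum over closed walks therefore gives
\[
\big|\tr(\beta I-\mathcal N')^j\big|\le d\,\tr(\beta I-\mathcal N_0)^j\qquad\text{for all }j\ge0 .
\]
Summing the exponential series yields $\tr\exp(-\theta\mathcal N')\le2d$. Each eigenvalue of $\mathcal N'$ below $1/\theta$ contributes more than $1/3$ to this trace, so there are fewer than $6d$ of them. The same then holds for $\mathcal N$.
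\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
\emph{Applying $\mathcal G$.} We have $\mathcal G=\Pi^{1/2}S_C^{-1}\Pi^{1/2}$. Lemma~\ref{lem:cuts} and the bound $\lambda\le\sigma\max_ew_e$ give $\norm{\mathcal G}\le12\sigma\lambda/s\le(n\rho)^{O(1)}$. Using Theorem~\ref{thm:bdd} with accuracy $\xi$ computes $\mathcal Gy$ with Euclidean error at most $\xi\norm{\mathcal G}\norm y$. So for any $\eta=n^{-O(1)}$ we can compute $\mathcal Gy$ to within $\eta\norm y$ in $\Ot(|C|+|E(G[C])|)$ time. The condition number of $S_C$ is $(n\rho)^{O(1)}$, so we can certify each solve from its residual and repeat it if necessary. This makes the failure probability polynomially small in $n$ even when $C$ is small.

\emph{The power method.} Let $P$ be an orthogonal projection, and suppose that $\Lambda=\norm{P\mathcal GP}>4\theta$. With high probability, a random unit vector $y$ has a component of size at least $n^{-O(1)}$ along a top eigenvector of $P\mathcal GP$. For a suitable $q=O(\log n)$, the vector $(P\mathcal GP)^qy$ then has norm at least $n^{-O(1)}\Lambda^q$ and Rayleigh quotient at least $3\Lambda/4$. Since $\Lambda\ge1$, using approximate products changes this vector by at most $((1+\eta)^q-1)\Lambda^q$. For a small enough $\eta=n^{-O(1)}$, we therefore obtain a unit vector $v$ in the range of $P$ with
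\[
v^*\mathcal Gv\ge\Lambda/2>2\theta .
\]

\emph{The basis.} For $j=1,\dots,6d$, let $P_j$ be the projection onto the orthogonal complement of the vectors $v_i,v_i'$ with $i<j$, and stop if $P_j=0$. Run the power method on $P_j\mathcal GP_j$ to obtain a unit vector $v_j$ in the range of $P_j$. If it returns zero, take any such unit vector. Then compute $v_j'$ with
\[
\norm{v_j'-\mathcal Gv_j}\le\theta/(6d).
\]
Let the columns of $Y$ be an orthonormal basis for the span of all the $v_j$ and $v_j'$, and let $P=I-YY^*$. The matrix $Y$ has at most $12d$ columns.

We claim that $\norm{P\mathcal GP}\le4\theta$. Suppose not. Then the loop did not stop early, and $\norm{P_j\mathcal GP_j}>4\theta$ for every $j$, because the range of $P_j$ contains that of $P$. So $v_j^*\mathcal Gv_j>2\theta$ for every $j$. The vectors $v_j$ are orthonormal, and for $i<j$,
\[
|v_j^*\mathcal Gv_i|=|v_j^*(\mathcal Gv_i-v_i')|\le\theta/(6d).
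\]
By Gershgorin's theorem, all $6d$ eigenvalues of the matrix $(v_j^*\mathcal Gv_i)_{j,i}$ exceed $\theta$. By interlacing, $\mathcal G$ then has $6d$ eigenvalues that exceed $\theta$. This contradicts Lemma~\ref{lem:count} and proves the claim.

Finally let $Q^C=\Pi^{-1/2}Y$, with blocks $Q^C_u$. For any $x$,
\[
\min_a\norm{x-Q^Ca}_\Pi^2
=\norm{P\Pi^{1/2}x}^2
\le\norm{P\mathcal G^{1/2}}^2\,\norm{\mathcal N^{1/2}\Pi^{1/2}x}^2
=\norm{P\mathcal GP}\,\norm x_{S_C}^2
\le4\theta\norm x_{S_C}^2 .
\]
The construction uses $O(d\log n)$ approximate products with $\mathcal G$, which gives the stated running time.
\end{proof}

\end{document}
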